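\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{parskip}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{Vanishing of 1-bounded entropy via relative amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that 1-bounded entropy is monotone under relative amenability: if $P$ is amenable relative to $N$ inside a tracial von Neumann algebra $M$, then
$$h(P:M)\leq h(N:M).$$
From a local form of this inequality we deduce that $h(L(G))\leq0$ for every countable inner amenable group $G$, which solves a problem of Hayes and Kunnawalkam Elayavalli. We also disprove their conjecture that the same holds for inner amenable $C^*$-probability spaces. The counterexample is separable and simple, has a unique trace, and has GNS completion $L(\F_\infty)$.
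\end{abstract}

\section{Introduction}

The 1-bounded entropy $h(N:M)$ of an inclusion of tracial von Neumann algebras counts, up to unitary conjugacy, the matricial microstates of $N$ that extend to $M$. It was defined by Hayes \cite{Hay18}, following Voiculescu \cite{Voi96} and Jung \cite{Jun07} (see also \cite{HJNS21,HJKE25}). A diffuse algebra $M$ is strongly 1-bounded exactly when $h(M):=h(M:M)<+\infty$. Free group factors have $h=+\infty$, whereas amenability, a Cartan subalgebra or property $\Gamma$ forces $h\leq0$. Vanishing is a more robust condition than finiteness, because it survives increasing unions as well as joins over diffuse intersections.

A countable group is \emph{inner amenable} if it carries an atomless mean that is invariant under conjugation. (For icc groups this is the original definition of \cite{Eff75}. In general one has to exclude atoms, as the example $\F_2\times\mathbb Z/2$ shows.) An icc group $G$ is inner amenable if $L(G)$ has property $\Gamma$ \cite{Eff75}, but not conversely \cite{Vae12}. In 2019 Ueda asked whether inner amenability is enough for strong 1-boundedness (see \cite{HKE26}). Hayes and Kunnawalkam Elayavalli \cite{HKE26} showed that it is for non-sofic icc groups and, using \cite{TD20,Shl21}, for finitely presented sofic groups. They left open whether
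\begin{equation}\label{eq:inner}
h(L(G))\leq0\quad\text{for every countable inner amenable group }G.
\end{equation}
They conjectured that $h(L(G))<+\infty$ for all such groups \cite[Conjecture 2.3]{HKE26}, and that the analogue of \eqref{eq:inner} holds for inner amenable $C^*$-probability spaces \cite[Conjecture 2.5]{HKE26}.

We approach these questions through relative amenability. Recall from \cite{OP10} that, for $P,N\subseteq M$, the algebra $P$ is \emph{amenable relative to $N$} if the basic construction $\langle M,e_N\rangle$ has a $P$-central state that restricts to the trace on $M$. When $P=M$ one calls $N$ \emph{co-amenable} \cite{MP03}. The behavior of fullness, of strong ergodicity, and of rigidity for malleable deformations under such inclusions is studied in \cite{BMO20}, \cite{Hay26} and \cite{Dri23}. The corresponding statement for entropy is
\begin{equation}\label{eq:mono}
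h(P:M)\leq h(N:M)\quad\text{whenever $P$ is amenable relative to $N$.}
\end{equation}
This is known, for instance, if $P$ is amenable or is generated by unitaries normalizing a diffuse $N$ \cite{Hay18}. In general, however, $P$ need not contain, normalize or even intersect $N$ nontrivially.

We prove \eqref{eq:mono} and \eqref{eq:inner}, and we give a counterexample to the conjecture on $C^*$-probability spaces. Relative amenability allows one to write $x\approx\xi^*\Phi(x)\xi$ for $x\in P$, where $\Phi(x)$ is a matrix over $N$ and $\xi$ is a column over $M$. Up to conjugacy, the only information that is not contained in $N$ is the range $\xi\xi^*$. This element is almost fixed by an averaging operator that has small norm on the coarse bimodule. In an $n\times n$ matrix model such an operator has only $o(n^2)$ large singular values, so $\xi\xi^*$ carries no entropy. Here we combine the dimension count of \cite{Voi96,Hay18} with a spectral gap argument in the style of \cite{Con76,Pop07}.

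The proof allows $N$ to change with the accuracy of the approximation, and so it applies to the stabilizers of an amenable action. For an inner amenable group we apply it to the centralizers of random tuples. If that fails, the tuples generate finite groups, and splicing a random sequence with its conjugates produces a regular subalgebra of vanishing entropy.

\section{Main Results}

We begin with the operator-algebraic and group-theoretic arguments, none of which involves entropy. The definition of $h$, and the deduction of \eqref{eq:inner} and \eqref{eq:mono}, come in Section \ref{sec:entropy}.

In what follows $(M,\tau)$ is a tracial von Neumann algebra with separable predual, and $P,N\subseteq M$ are unital von Neumann subalgebras. Embeddings are unital and trace-preserving, and are applied to matrices entry by entry. For a rectangular matrix $a$ over $M$ we use the unnormalized norm $\norm{a}_2^2=\sum_{i,j}\norm{a_{ij}}_2^2$. For operators $a_1,\dots,a_d$ we write
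$$\kappa(a_1,\dots,a_d)=\Big\lVert\frac1d\sum_{i=1}^d a_i\otimes\overline{a_i}\Big\rVert_{\min}.$$
This quantity does not increase when a completely positive contraction is applied to the $a_i$.

We need two facts from \cite[Section 2]{Haa85}. First, a finite von Neumann algebra $Q$ that is not amenable has a nonzero central projection $z$ and unitaries $u_1,\dots,u_d$ of $Qz$ with $\kappa(u_1,\dots,u_d)<1$. Second,
\begin{equation}\label{eq:CS}
\Big\lVert\frac1d\sum_{i=1}^d a_i\otimes\overline{b_i}\Big\rVert_{\min}\leq\kappa(a_1,\dots,a_d)^{1/2}\,\kappa(b_1,\dots,b_d)^{1/2}.
\end{equation}

\begin{defn}
Let $F\subset P$ be finite and let $\delta>0$. An \emph{$(F,\delta)$-factorization through $N$} consists of a completely positive contraction $\Phi:P\to M_k(N)$ and a contraction $\xi\in M_{k\times1}(M)$, for some $k$, such that
$$\tau(\xi^*\xi)\geq1-\delta\qquad\text{and}\qquad\norm{\Phi(x)\xi-\xi x}_2\leq\delta\quad(x\in F).$$
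We call $P$ \emph{locally amenable relative to} a family $\mathcal F$ of subalgebras of $M$ if for all $F$ and $\delta$ there is an $(F,\delta)$-factorization through some member of $\mathcal F$.
\end{defn}

\begin{thm}\label{thm:core}
Let $F\subset P$ be a finite set of self-adjoint contractions, and let $\epsilon>0$. There are $\delta>0$, a central projection $z\in P$, and unitaries $u_1,\dots,u_d$ of $Pz$ with $\kappa(u_1,\dots,u_d)\leq\frac14$, for which the following holds.

Put $F'=Fz\cup\{u_1,\dots,u_d\}$. Let $(\Phi,\xi)$ be an $(F',\delta)$-factorization through any subalgebra of $M$, and put $v_i=\Phi(u_i)$ and $p=\xi z\xi^*$. Suppose that $\rho,\sigma,\sigma'$ are embeddings of $M$ into a $\mathrm{II}_1$ factor $Q$ such that
\begin{enumerate}[(i)]
\item any two of them differ by at most $\delta$ in $\norm{\cdot}_2$ on each element of $\Phi(F')$;
\item $y=\sigma(p)-\sigma'(p)$ satisfies
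$\big\lVert\frac1d\sum_i\rho(v_i)\,y\,\rho(v_i)^*\big\rVert_2\leq\frac12\norm{y}_2+\delta$.
\end{enumerate}
Then there is a unitary $U\in Q$ with $\norm{\sigma'(x)-U\sigma(x)U^*}_2<\epsilon$ for all $x\in F$.
\end{thm}

\begin{proof}
Let $z_a$ be the largest central projection of $P$ such that $Pz_a$ is amenable. By the first fact above and a maximality argument, $1-z_a$ is a sum of orthogonal central projections $z_j$ such that each $Pz_j$ has a tuple of unitaries with $\kappa<1$. Replacing this tuple by all of its words of a large fixed length, we may assume $\kappa\leq\frac14$.

Choose $z=z_1+\dots+z_r$ so that $z_0=1-z_a-z$ satisfies $\norm{z_0}_2\leq\epsilon/8$. Repeat the $r$ tuples until they have a common length $d$, and let $u_1,\dots,u_d$ be their direct sums. By \eqref{eq:CS}, $\kappa(u_1,\dots,u_d)\leq\frac14$. (If $z=0$, take $d=1$ and $u_1=0$.) Since $Pz_a$ is hyperfinite \cite{Con76}, there is a finite-dimensional $*$-subalgebra $B\subset P$ with unit $1-z$, and there are $b_x\in B$, such that
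\begin{equation}\label{eq:B}
\norm{x(1-z)-b_x}_2\leq\epsilon/4\qquad(x\in F).
\end{equation}
Fix $0<\delta\leq1/162$ with $3\delta+2\sqrt{3\delta}<\epsilon/2$.

Now let $\Phi,\xi,\rho,\sigma,\sigma'$ be as in the statement, and put $\zeta=\xi z$, so that $p=\zeta\zeta^*$. As $z$ is central in $P$,
\begin{equation}\label{eq:zeta}
\tau(z-\zeta^*\zeta)\leq\delta,\qquad\norm{\Phi(a)\zeta-\zeta a}_2\leq\delta\quad(a\in F').
\end{equation}
We have $p=(\zeta u_i)(\zeta u_i)^*$, and therefore $\norm{v_ipv_i^*-p}_2\leq2\delta$. Write $\Theta(b)=\frac1d\sum_i\rho(v_i)b\rho(v_i)^*$ for $b\in M_k(Q)$. Since $p$ and the $v_i$ are contractions, (i) gives $\norm{\Theta(\sigma(p))-\sigma(p)}_2\leq4\delta$, and likewise for $\sigma'$. Together with (ii) this yields
$$\norm{y}_2\leq\norm{\Theta(y)}_2+8\delta\leq\tfrac12\norm{y}_2+9\delta,$$
so that $\norm{y}_2\leq18\delta$.

Consider the contraction $w=\sigma'(\zeta)^*\sigma(\zeta)\in\sigma'(z)Q\sigma(z)$. By \eqref{eq:zeta},
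$$\norm{p}_2^2=\tau((\zeta^*\zeta)^2)\geq2\tau(\zeta^*\zeta)-\tau(z)\geq\tau(z)-2\delta.$$
Hence
$$\norm{w}_2^2=(\mathrm{Tr}_k\otimes\tau)\big(\sigma(p)\sigma'(p)\big)=\norm{p}_2^2-\tfrac12\norm{y}_2^2\geq\tau(z)-2\delta-162\delta^2\geq\tau(z)-3\delta.$$
Because $Q$ is a finite factor, we can write $w=w_0\abs{w}$ with $w_0^*w_0=\sigma(z)$ and $w_0w_0^*=\sigma'(z)$. Using $(1-t)^2\leq1-t^2$ on $[0,1]$, we get
$$\norm{w_0-w}_2^2=\norm{\sigma(z)-\abs{w}}_2^2\leq\tau(z)-\norm{w}_2^2\leq3\delta.$$

Let $a=xz$ with $x\in F$. Both $a$ and $\Phi(a)$ are self-adjoint. By \eqref{eq:zeta}, (i), and the adjoint of \eqref{eq:zeta}, each step in
$$w\sigma(a)\ \approx\ \sigma'(\zeta)^*\sigma(\Phi(a))\sigma(\zeta)\ \approx\ \sigma'(\zeta)^*\sigma'(\Phi(a))\sigma(\zeta)\ \approx\ \sigma'(a)w$$
has error at most $\delta$ in $\norm{\cdot}_2$. Therefore
\begin{equation}\label{eq:w0}
\norm{w_0\sigma(xz)-\sigma'(xz)w_0}_2\leq3\delta+2\sqrt{3\delta}<\epsilon/2.
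\end{equation}
Finally, $\sigma$ and $\sigma'$ induce the same trace on the finite-dimensional algebra $B$. So there is a partial isometry $w_1\in Q$ from $\sigma(1-z)$ onto $\sigma'(1-z)$ with $w_1\sigma(b)=\sigma'(b)w_1$ for all $b\in B$. By \eqref{eq:B} and \eqref{eq:w0}, the unitary $U=w_0+w_1$ has the required property.
\end{proof}

\begin{rem}
The data $\delta,z,u_1,\dots,u_d$ are chosen before the factorization. They depend neither on $k$ nor on the subalgebra through which one factors, and this is what allows us to work with a family $\mathcal F$.
\end{rem}

We next describe two sources of factorizations. An action on a set is called amenable if it has an invariant mean.

\begin{lem}\label{lem:examples}
\begin{enumerate}[(a)]
\item If $P$ is amenable relative to $N$ inside $M$, then $P$ is locally amenable relative to $\{N\}$.
\item Let $H\leq G$ be countable groups, and let $H$ act amenably on a set $Y$ with stabilizers $H_y$. Then $L(H)\subseteq L(G)$ is locally amenable relative to $\{L(H_y):y\in Y\}$.
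\end{enumerate}
\end{lem}

\begin{proof}
(a) Fix a finite set $F\subset P$. Apply Day's convexity argument and the Powers--St\o rmer inequality to the $P$-central state, as in the proof of \cite[Theorem 2.1]{OP10}. This gives positive unit vectors $\eta\in L^2(\langle M,e_N\rangle)$ for which $\max_{x\in F}\norm{x\eta-\eta x}_2$ is arbitrarily small and the state $a\mapsto\langle\eta a,\eta\rangle$ on $M$ is arbitrarily close to $\tau$ in norm.

As a right $N$-module, $L^2(M)\cong q(\ell^2\otimes L^2(N))$ for a projection $q\in B(\ell^2)\overline\otimes N$. The left action becomes a $*$-homomorphism $\pi:M\to q(B(\ell^2)\overline\otimes N)q$. Thus
$$L^2(\langle M,e_N\rangle)\cong L^2(M)\otimes_NL^2(M)\cong q(\ell^2\otimes L^2(M)).$$
We may therefore regard $\eta$ as a column over $L^2(M)$. Then $\pi(x)\eta-\eta x$ is small for $x\in F$, and $D=\eta^*\eta\in L^1(M)$ is close to $1$.

Let $f(t)=\min(1,t^{-1/2})$. The column $\eta f(D)$ is a contraction, and
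$$\norm{\eta-\eta f(D)}_2^2=\tau\big((D^{1/2}-1)_+^2\big)\leq\norm{D-1}_1.$$
For large $k$, take $\xi$ to be the first $k$ entries of $\eta f(D)$, and take $\Phi(x)$ to be the upper left $k\times k$ corner of $\pi(x)$.

(b) The action has F\o lner sets. Splitting such a set along orbits shows that we may take it inside a single orbit, say $Y_0=\{g_1y,\dots,g_ky\}$ with $\abs{Y_0}=k$. Define
$$\Phi(x)_{ij}=E_{L(H_y)}(\lambda_{g_i}^*x\lambda_{g_j}),\qquad\xi_i=k^{-1/2}\lambda_{g_i}^*.$$
Then $\Phi$ is unital and completely positive, and $\xi^*\xi=1$. For $g\in H$, the $i$-th entry of $\Phi(\lambda_g)\xi$ equals $\xi_i\lambda_g$ if $g_iy\in gY_0$, and is zero otherwise. So for $x=\sum_gc_g\lambda_g\in L(H)$,
$$\norm{\Phi(x)\xi-\xi x}_2^2=\sum_{g\in H}\abs{c_g}^2\,\frac{\abs{Y_0\setminus gY_0}}{\abs{Y_0}}.$$
This tends to $0$ along a F\o lner sequence.
\end{proof}

\subsection{Inner amenable groups}

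We work with pairs of groups, since this costs nothing extra. The idea of passing to centralizers of tuples, and of separating the case in which the tuples generate finite groups, comes from Tucker-Drob's structure theory \cite{TD20}. The alternative (b) below is designed to be used with entropy.

\begin{lem}\label{lem:dichotomy}
Let $H\leq G$ be countable groups, and suppose that $G$ carries an atomless mean that is invariant under conjugation by $H$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item $H$ acts amenably on a set in such a way that every stabilizer centralizes an infinite subgroup of $G$.
\item There is an infinite locally finite subgroup $K\leq G$ such that, for every $g\in H$, some locally finite subgroup $K_g\leq G$ has infinite intersection with both $K$ and $gKg^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be the set of finite tuples in $G$, of all lengths, that generate an infinite subgroup. The group $H$ acts on $Y$ by conjugation. If this action is amenable, then (a) holds. Otherwise there are a finite set $S\subset H$ and a constant $C$ such that
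$$\norm{\phi}_1\leq C\sum_{s\in S}\norm{s\cdot\phi-\phi}_1\qquad\text{for all nonnegative }\phi\in\ell^1(Y).$$
(If $Y$ is empty, this holds trivially.)

Let $y_1,y_2,\dots$ be independent random elements of $G$ with laws $\phi_1,\phi_2,\dots$. Apply the inequality to the restriction of $\phi_j\otimes\dots\otimes\phi_r$ to the invariant set $Y$. This gives
$$\mathbb P\big(\langle y_j,\dots,y_r\rangle\text{ is infinite}\big)\leq C\sum_{s\in S}\sum_{i\geq j}\norm{s\cdot\phi_i-\phi_i}_1 .$$
The events on the left increase with $r$, and the right side does not depend on $r$. Consequently, if $\sum_i\norm{s\cdot\phi_i-\phi_i}_1<\infty$ for all $s\in S$, then almost surely $\langle y_i:i\geq j\rangle$ is locally finite for some $j$.

The given mean assigns full mass to every cofinite set. By Day's argument there are therefore finitely supported probability measures $f_1,f_2,\dots$ on $G$, with pairwise disjoint supports, such that $\sum_i\norm{g\cdot f_i-f_i}_1<\infty$ for every $g\in H$. Let $x_i$ be independent with laws $f_i$. For $g\in H$, define the spliced sequence
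$$y_i^g=\begin{cases}x_i&\text{if $i$ is even,}\\ gx_ig^{-1}&\text{if $i$ is odd.}\end{cases}$$
Its terms are independent, with laws $f_i$ or $g\cdot f_i$. Since $\norm{sg\cdot f_i-g\cdot f_i}_1=\norm{g^{-1}sg\cdot f_i-f_i}_1$, the previous paragraph applies to it.

As $H$ is countable, we can fix an outcome for which the $x_i$ are distinct and every $g\in H$ has an index $j_g$ with $K_g=\langle y_i^g:i\geq j_g\rangle$ locally finite. Put $K=K_e$. Then $K\cap K_g$ contains $x_i$ for all large even $i$, and $gKg^{-1}\cap K_g$ contains $gx_ig^{-1}$ for all large odd $i$. So (b) holds.
\end{proof}

\subsection{Inner amenable \texorpdfstring{$C^*$}{C*}-probability spaces}

Let $A$ be a unital $C^*$-algebra with a faithful tracial state $\tau$. Following \cite[Definition 2.4]{HKE26}, we call $(A,\tau)$ \emph{inner amenable} if there are unit vectors $\xi_j\in L^2(A,\tau)$ with $\tau(\xi_j)=0$ and $\norm{a\xi_j-\xi_ja}_2\to0$ for all $a\in A$.

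Any nontrivial central projection of $A$ provides such vectors, so the case of interest is the one in which the GNS completion is a factor. Our example uses small commuting corners, in the spirit of \cite{Goo92,Vae12}.

\begin{thm}\label{thm:example}
There is a separable, simple, unital $C^*$-algebra $A$ with a unique tracial state $\tau$, such that $(A,\tau)$ is inner amenable and $W^*(A,\tau)\cong L(\F_\infty)$.
\end{thm}

\begin{proof}
Write $M=L(\F_\infty)=W^*(s_1,s_2,\dots)$, where the $s_i$ form a free standard semicircular family. Given $m\geq1$ and $0<t<1$, take a projection $q\in W^*(s_{m+1})$ of trace $t$. Set $i'=i$ for $i\leq m$ and $i'=i+1$ for $i>m$, and put
$$\widetilde s_i=t^{-1/2}\,qs_{i'}q+(1-t)^{-1/2}\,(1-q)s_{i'}(1-q).$$
The projection $q$ is free from $(s_{i'})_i$. By \cite{Voi90}, each of the two summands is then a free standard semicircular family in its own corner, with respect to the normalized trace of that corner. Hence $(\widetilde s_i)_i$ is a free standard semicircular family in $M$.

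It follows that $s_i\mapsto\widetilde s_i$ defines an embedding $\iota:M\to M$ whose range commutes with $q$. For $i\leq m$,
$$\norm{\widetilde s_i-s_i}_2^2=2-2t^{3/2}-2(1-t)^{3/2}.$$
So $\iota\to\mathrm{id}$ pointwise in $\norm{\cdot}_2$ as $m\to\infty$ and $t\to0$.

Let $(a_l)_{l\geq1}$ be $\norm{\cdot}_2$-dense in the unit ball of $M$. Choose successively embeddings $\iota_1,\iota_2,\dots$ of this form, with projections $q_1,q_2,\dots$ of traces $t_1,t_2,\dots$, such that
$$\norm{\iota_r(b)-b}_2\leq2^{-r}\quad\text{for }b=\iota_{r-1}\cdots\iota_j(a_l),\quad j,l\leq r.$$
Here $b=a_l$ when $j=r$. The pointwise limits $\theta_j=\lim_r\iota_r\cdots\iota_j$ then exist in $\norm{\cdot}_2$ and are embeddings of $M$ into itself. They satisfy $\theta_j=\theta_{j+1}\iota_j$, and $\norm{\theta_j(a_l)-a_l}_2\leq2^{1-j}$ for $l\leq j$. Thus the subfactors $M_j=\theta_j(M)$ increase, and the projection $e_j=\theta_{j+1}(q_j)$ commutes with $M_j$.

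We now choose increasing separable unital $C^*$-subalgebras $A_j\subset M_j$ with $\theta_j(a_l)\in A_j$ for $l\leq j$. By Dixmier's averaging theorem in $M_j$, we can arrange that for every $a\in A_j$ the scalar $\tau(a)$ lies in the norm-closed convex hull of $\{uau^*:u\in\mathcal U(A_{j+1})\}$. It suffices to arrange this for a countable dense set of elements $a$, which takes countably many unitaries.

Let $A$ be the norm closure of $\bigcup_jA_j$. It is weakly dense in $M$. The averaging property passes to $A$. It shows that $\tau$ is the only tracial state and, as $\tau$ is faithful, that $A$ is simple.

Finally, $\xi_j=(e_j-t_j)/\sqrt{t_j(1-t_j)}$ is a unit vector in $L^2(M)=L^2(A,\tau)$ with trace zero, and it commutes with $A_j$. For $a\in A$ we get $\norm{a\xi_j-\xi_ja}_2\leq2\inf_{b\in A_j}\norm{a-b}\to0$.
\end{proof}

\subsection{Microstates and 1-bounded entropy}\label{sec:entropy}

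We use the description of $h$ in terms of unitary orbits, as in \cite[Appendix A]{Hay18} and \cite{HJNS21,HJKE25}, with all self-adjoint elements of $M$ as generators.

For a finite set $E\subset M_{\mathrm{s.a.}}$, integers $m,n\geq1$ and $\gamma>0$, let $\Gamma(E;m,\gamma,n)$ be the set of maps $\sigma:E\to M_n(\C)_{\mathrm{s.a.}}$ such that $\norm{\sigma(a)}\leq\norm{a}$ for $a\in E$ and
$$\abs{\mathrm{tr}_n(\sigma(a_1)\cdots\sigma(a_r))-\tau(a_1\cdots a_r)}<\gamma\qquad(a_1,\dots,a_r\in E,\ r\leq m).$$
For $F\subseteq E$, define a pseudometric on this set by
$$d_F(\sigma,\sigma')=\min_{U\in\mathcal U(n)}\max_{a\in F}\norm{\sigma'(a)-U\sigma(a)U^*}_2,$$
where $\norm{\cdot}_2$ comes from the normalized trace $\mathrm{tr}_n$. Let $K_{F,\epsilon}(E;m,\gamma,n)$ be the least number of open $d_F$-balls of radius $\epsilon$ that cover $\Gamma(E;m,\gamma,n)$.

\begin{defn}[\cite{Hay18}, see also \cite{Jun07}]
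Put
$$h_\epsilon(F:M)=\inf_{E\supseteq F,\,m,\,\gamma}\ \limsup_{n\to\infty}\frac1{n^2}\log K_{F,\epsilon}(E;m,\gamma,n).$$
The \emph{1-bounded entropy of $N$ in the presence of $M$}, written $h(N:M)$, is the supremum of $h_\epsilon(F:M)$ over all finite $F\subset N_{\mathrm{s.a.}}$ and all $\epsilon>0$.
\end{defn}

The value is $-\infty$ if $M$ is not Connes-embeddable, and lies in $[0,+\infty]$ otherwise. It is increasing in $N$, and $h(N:M)\leq h(N)$. We will also use the following results of \cite{Hay18} (see also \cite{HJNS21}).
\begin{enumerate}[(H1)]
\item If $N$ is amenable, then $h(N:M)\leq0$.
\item If $N$ is diffuse, then $h(\mathcal N_M(N)'':M)=h(N:M)$, where $\mathcal N_M(N)$ is the normalizer.
\item If $N$ is diffuse and $h(N:M)\leq0$, then $N$ lies in a subalgebra $\Pi$ with $h(\Pi:M)\leq0$ that contains every subalgebra $N_1$ such that $h(N_1:M)\leq0$ and $N_1\cap\Pi$ is diffuse. This follows from \cite[Lemmas A.10 and A.12]{Hay18}. One calls $\Pi$ the \emph{Pinsker algebra} of $N$.
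\item $h(L(\F_\infty))=+\infty$.
\end{enumerate}

The next theorem converts Theorem \ref{thm:core} into an entropy estimate.

\begin{thm}\label{thm:mono}
If $P$ is locally amenable relative to $\mathcal F$, then $h(P:M)\leq\sup_{N\in\mathcal F}h(N:M)$.
\end{thm}

\begin{proof}
Suppose not. After rescaling, there are a finite set $F\subset P$ of self-adjoint contractions, an $\epsilon>0$, and real numbers $c_1,c_2$ with
$$\sup_{N\in\mathcal F}h(N:M)<c_1<c_2<h_\epsilon(F:M).$$
Take $\delta,z,u_1,\dots,u_d$ and $F'$ from Theorem \ref{thm:core}. Let $(\Phi,\xi)$ be an $(F',\delta)$-factorization through some $N\in\mathcal F$, of size $k$, and put $v_i=\Phi(u_i)$ and $p=\xi z\xi^*$. We will construct embeddings $\rho,\sigma,\sigma'$ that satisfy (i) and (ii) but not the conclusion of Theorem \ref{thm:core}.

Let $F_N\subset N$ consist of the real and imaginary parts of the entries of the matrices in $\Phi(F')$, and put $\eta=\delta/(4k)$. Since $h_\eta(F_N:M)<c_1$, there are $E_0\supseteq F_N$, $m_0$ and $\gamma_0$ such that $K_{F_N,\eta}(E_0;m_0,\gamma_0,n)\leq e^{c_1n^2}$ for all large $n$.

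Choose finite sets $E_0\subseteq E_1\subseteq\cdots$ of self-adjoint elements whose union generates $M$. We require $E_1$ to contain $F$ and the real and imaginary parts of the entries of $p$. Choose also $m_j\geq m_0$ and $\gamma_j\leq\gamma_0$ with $m_j\to\infty$ and $\gamma_j\to0$. A microstate defined on $E_j$, $j\geq1$, can be applied to $p$ and to the elements of $\Phi(F')$, entry by entry and through real and imaginary parts. The resulting elements of $M_k(M_n(\C))$ have operator norm at most $2k$.

Since $h_\epsilon(F:M)>c_2$, there are $n_j\to\infty$ and sets $\Omega_j\subseteq\Gamma(E_j;m_j,\gamma_j,n_j)$ with $\abs{\Omega_j}\geq e^{c_2n_j^2}$ whose distinct elements are at $d_F$-distance at least $\epsilon$. For large $j$, at least $e^{(c_2-c_1)n_j^2}$ of these elements restrict into one and the same $d_{F_N}$-ball of radius $\eta$. Keep only these, and conjugate each of them by a unitary so that it is within $\eta$ of the center of the ball on $F_N$. This does not affect $d_F$. We now have $\abs{\Omega_j}\geq e^{(c_2-c_1)n_j^2}$, and
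\begin{equation}\label{eq:close}
\norm{\sigma(b)-\sigma'(b)}_2\leq4k\eta=\delta\qquad(\sigma,\sigma'\in\Omega_j,\ b\in\Phi(F')).
\end{equation}

Fix $\rho_j\in\Omega_j$, and consider the operator
$$\Theta_j(b)=\frac1d\sum_{i=1}^d\rho_j(v_i)\,b\,\rho_j(v_i)^*$$
on the Hilbert space $M_k(M_{n_j}(\C))$. It is unitarily equivalent to $\frac1d\sum_i\rho_j(v_i)\otimes\overline{\rho_j(v_i)}$. These operators are uniformly bounded, and their normalized $*$-moments converge to those of $\frac1d\sum_iv_i\otimes\overline{v_i}$. The limiting operator has norm
$$\kappa(v_1,\dots,v_d)\leq\kappa(u_1,\dots,u_d)\leq\tfrac14.$$
So the number $r_j$ of singular values of $\Theta_j$ that exceed $\frac12$ is $o(n_j^2)$. Write $\Theta_j=T_j+R_j$, where $T_j$ has rank $r_j$, $\norm{T_j}\leq\norm{\Theta_j}$ and $\norm{R_j}\leq\frac12$.

The vectors $T_j(\sigma(p))$, for $\sigma\in\Omega_j$, lie in a space of complex dimension $r_j$, inside a ball whose radius $C$ depends only on $k$. That ball is covered by $(1+4C/\delta)^{2r_j}=e^{o(n_j^2)}$ balls of radius $\delta/2$. Hence for large $j$ there are distinct $\sigma_j,\sigma_j'\in\Omega_j$ such that $y_j=\sigma_j(p)-\sigma_j'(p)$ satisfies $\norm{T_j(y_j)}_2\leq\delta$. It follows that
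\begin{equation}\label{eq:contract}
\norm{\Theta_j(y_j)}_2\leq\tfrac12\norm{y_j}_2+\delta.
\end{equation}

Let $Q$ be the tracial ultraproduct of the algebras $M_{n_j}(\C)$ along a free ultrafilter. It is a $\mathrm{II}_1$ factor, and the sequences $(\rho_j),(\sigma_j),(\sigma_j')$ define embeddings $\rho,\sigma,\sigma':M\to Q$. By \eqref{eq:close} and \eqref{eq:contract}, these satisfy (i) and (ii). Theorem \ref{thm:core} gives a unitary $U\in Q$ with $\max_{x\in F}\norm{\sigma'(x)-U\sigma(x)U^*}_2<\epsilon$. Lifting $U$ to a sequence of unitary matrices contradicts $d_F(\sigma_j,\sigma_j')\geq\epsilon$.
\end{proof}

\begin{cor}
If $P$ is amenable relative to $N$ inside $M$, then $h(P:M)\leq h(N:M)$. In particular:
\begin{enumerate}[(a)]
\item If $N\subseteq M$ is diffuse and co-amenable, then $h(M)=h(N:M)\leq h(N)$. So $M$ is strongly 1-bounded whenever $N$ is.
\item A Pinsker algebra $\Pi\subseteq M$ contains every subalgebra that is amenable relative to $\Pi$ and has diffuse intersection with it.
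\end{enumerate}
\end{cor}

\begin{proof}
The inequality follows from Lemma \ref{lem:examples}(a) and Theorem \ref{thm:mono}. For (a), take $P=M$. For (b), take $N=\Pi$ and use (H3).
\end{proof}

\begin{thm}\label{thm:inner}
Let $H\leq G$ be countable groups. If $G$ carries an atomless mean that is invariant under conjugation by $H$, then $h(L(H):L(G))\leq0$.
\end{thm}

\begin{proof}
Put $M=L(G)$, and apply Lemma \ref{lem:dichotomy}.

In case (a), each stabilizer $H_y$ centralizes an infinite subgroup of $G$. The algebra of that subgroup is diffuse, so it contains a diffuse abelian subalgebra $B$, and $L(H_y)\subseteq B'\cap M\subseteq\mathcal N_M(B)''$. By (H1) and (H2), $h(L(H_y):M)\leq0$. Lemma \ref{lem:examples}(b) and Theorem \ref{thm:mono} now give $h(L(H):M)\leq0$.

In case (b), $L(K)$ is diffuse and amenable. Let $\Pi$ be its Pinsker algebra, and fix $g\in H$. The algebra $L(K_g)$ is amenable, and its intersection with $\Pi$ contains the diffuse algebra $L(K\cap K_g)$. By (H1) and (H3), $L(K_g)\subseteq\Pi$.

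It follows that $\lambda_g\Pi\lambda_g^*\cap\Pi$ contains the diffuse algebra $L(gKg^{-1}\cap K_g)$. Since $h(\lambda_g\Pi\lambda_g^*:M)=h(\Pi:M)\leq0$, (H3) gives $\lambda_g\Pi\lambda_g^*\subseteq\Pi$. This holds for every $g\in H$, so $H$ normalizes $\Pi$. By (H2), $h(L(H):M)\leq h(\Pi:M)\leq0$.
\end{proof}

Taking $H=G$ in Theorem \ref{thm:inner}, and combining Theorem \ref{thm:example} with (H4), we obtain the answers to the questions raised in the introduction.

\begin{cor}
Every countable inner amenable group $G$ satisfies $h(L(G))\leq0$. In particular, \cite[Conjecture 2.3]{HKE26} holds. On the other hand, there is a separable, simple, monotracial, inner amenable $C^*$-probability space $(A,\tau)$ with $h(W^*(A,\tau))=+\infty$, so \cite[Conjecture 2.5]{HKE26} is false.
\end{cor}

\end{document}
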